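# Higher L²-torsion and L²-eta forms: unconditional existence and Lück approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the L²-eta form of a family of signature operators, and all positive-degree components of the L²-analytic torsion form, exist and are smooth without any spectral hypothesis. They satisfy Lück approximation in the C^∞ topology, along every residual tower and with arbitrary flat coefficients. This answers two questions of Azzali, Goette and Schick. The method also shows that the higher harmonic signature of every even-dimensional oriented Riemannian foliation of a closed manifold is the leafwise integral of the L-class. We deduce an approximation theorem for Igusa–Klein torsion and a family version of the Chang–Weinberger theorem.

## 1. Introduction

Let $E\to B$ be a smooth fibre bundle over a connected manifold, with closed connected fibre $Z$ of dimension $n$. Let $\mathcal F\to E$ be a flat bundle of finitely generated Hilbertian modules over a finite von Neumann algebra $(\mathcal A,\tau)$. The basic example has fibre $\ell^2\Gamma$ and comes from a normal covering with group $\Gamma$.

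The L²-torsion form and the L²-eta form are time integrals of heat kernel expressions. The difficulty is convergence at large time, because the spectrum of the fibrewise Laplacian may accumulate at zero.

### Known results

- Gong–Rothenberg [GR] and Azzali [Az] constructed these forms assuming regular spectral projections and bounds on the Novikov–Shubin invariants.
- Azzali–Goette–Schick [AGS] constructed them as continuous forms in two cases: positive Novikov–Shubin invariants, or an L²-acyclic fibre of determinant class. So–Su [SS] proved smoothness of the torsion form in the first case. Novikov–Shubin invariants can vanish [Gr].
- In degree zero, the L²-eta invariant always exists and satisfies approximation [CG, LS]. Degree-zero torsion needs determinant class, and its approximation conjecture for CW complexes is false [Ka].
- For Riemannian foliations, the Chern characters of the index class and the index bundle agree under regularity assumptions and lower bounds on the Novikov–Shubin invariants [HL, BH1]. For general Dirac operators some hypothesis is necessary [BHW].

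Question 6.10 of [AGS] asks whether the L²-eta form exists with no hypothesis. Remark 6.6 there asks whether the higher torsions of a tower of finite coverings converge to the higher L²-torsion. We answer both affirmatively.

### New results

Write $\eta$ for the L²-eta form of the signature operator, and $\mathcal T$ for the **positive-degree part** of the L²-torsion form. Statements about $\eta$ include the usual orientation and duality data, recalled in §2. Let $H\to B$ be the flat bundle of reduced fibrewise L²-cohomology, with its L²-metric.

**Theorem A.** For all $E\to B$ and $\mathcal F$, the integrals defining $\mathcal T$ and $\eta$ converge absolutely in $C^m(K)$, for every $m$ and every compact $K\subset B$. The resulting smooth forms satisfy

$$d\mathcal T=\Big[\int_{E/B}e(TZ)\operatorname{ch}^\circ_\tau(\mathcal F)-\operatorname{ch}^\circ_\tau(H)\Big]^{[>1]},\qquad d\eta=\int_{E/B}L(TZ)\,p_\tau(\mathcal F)-p_\tau(H).$$

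Here $\operatorname{ch}^\circ_\tau$ and $p_\tau$ are the characteristic forms of [AGS, §3], and $p_\tau(H)$ is omitted for odd $n$.

Next fix a flat complex bundle $F\to E$ of finite rank, with a metric. A homomorphism $\xi:\pi_1E\to U(\mathcal A)$, where $\tau(1)=1$, defines a unitary flat bundle with fibre $\ell^2\mathcal A$. Take $\mathcal F$ to be its tensor product with $F$. Denote the resulting forms by $\mathcal T_\xi$ and $\eta_\xi$, and put $b_\xi=\dim_\tau H$.

**Theorem B.** For every $m$ and compact $K$ there is a constant $C$, independent of the algebras and representations, such that the following hold. They also hold with $\eta$ in place of $\mathcal T$.

1. $\|\mathcal T_\xi\|_{C^m(K)}\le C$ for all $\xi$.
2. If the characters $\tau_i\circ\xi_i$ converge pointwise to $\tau\circ\xi$, then
$$\limsup_i\|\mathcal T_{\xi_i}-\mathcal T_\xi\|_{C^m(K)}\le C\limsup_i|b_{\xi_i}-b_\xi|.$$
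3. Let $\tilde E\to E$ be a normal $\Gamma$-covering. Let $\Gamma_1\supset\Gamma_2\supset\cdots$ be normal subgroups of finite index with trivial intersection, and put $E_i=\tilde E/\Gamma_i$. Then the classical forms converge to the L²-form:
$$\frac{\mathcal T(E_i/B;F)}{[\Gamma:\Gamma_i]}\longrightarrow\mathcal T^{(2)}(\tilde E/B;F)\quad\text{in }C^m(K).$$

The restriction to positive degrees is necessary. The degree-zero torsion of a circle with holonomy $\zeta$ is a multiple of $\log|1-\zeta|$, which violates (1).

**Theorem C.** Let $\mathcal V$ be an oriented Riemannian foliation of a closed manifold $M$, with even-dimensional leaves. Let $\operatorname{sign}(\mathcal V)$ be its higher harmonic signature [BH2], the Chern character of the index bundle of the leafwise signature operator. Then, in Haefliger cohomology,
$$\operatorname{sign}(\mathcal V)=\int_{\mathcal V}L(T\mathcal V).$$

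This equality was anticipated in [BH2] and in the introduction of [AGS], which however treats only families of coverings. By the main theorem of [BH2], it implies that the right side is an oriented leafwise homotopy invariant of Riemannian foliations.

Two topological consequences, Corollaries D and E, are proved in §7.

### Method

We work in an algebra of operator families modulo an ideal whose elements have integrable trace norm at large time. Flatness makes this ideal stable under differentiation along $B$. Modulo the ideal, $(1+s^2\Delta)^{-1}$ behaves like the harmonic projection of an operator with a spectral gap.

The proof uses three known ideas:

- Cheeger and Gromov's observation that each spectral value contributes a bounded amount to an eta integral [CG];
- the resolvent of the first-order operator $X$, as in Bismut–Goette [BG];
- finite propagation speed [CGT].

## 2. Setting

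Choose a horizontal distribution, a vertical metric and an admissible metric on $\mathcal F$. Let $d$ be the fibrewise differential and $N$ the fibrewise degree. Put
$$D=d^*-d,\qquad D_+=d^*+d,\qquad \Delta=D_+^2=-D^2.$$
A *local operator* is a smooth $\mathcal A$-linear endomorphism of the bundle $\Lambda T^*Z\otimes\mathcal F$. We write $\operatorname{Tr}$ for the von Neumann trace on fibrewise operators, $\|\cdot\|_p$ for its $L^p$-norms, and $\operatorname{Str}=\operatorname{Tr}((-1)^N\,\cdot\,)$.

Let $\nabla$ be the connection on fibrewise forms given by Lie derivatives along horizontal lifts, and let $\nabla^*$ be its adjoint. With the time variable $t=4s^2$, the Bismut–Lott operators are
$$X_s=sD+R+s^{-1}R',\qquad \mathbb A_s=sD_++\nabla^u+s^{-1}R'',\qquad \mathbb A_s^2=-X_s^2.$$
Here $\nabla^u=\frac12(\nabla+\nabla^*)$ and $R=\frac12(\nabla^*-\nabla)$. The one-form $R$ and the two-forms $R',R''$ on $B$ have local coefficients, and $R$ commutes with $N$. Products are graded by total degree.

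For eta forms we assume, as in [AGS], that $TZ$ is oriented and that $\mathcal F$ is a flat duality bundle with a compatible metric, parallel if $n$ is odd. Let $J$ be the product of the chirality and duality involutions. It is local, and $JdJ=\pm d^*$. Hence $J$ commutes with $\Delta$.

Define
$$\alpha(s)=\operatorname{Str}\big(N(1+2X_s^2)e^{X_s^2}\big)^{[>0]},\qquad \beta(s)=\operatorname{Tr}\big(J\,s\partial_s\mathbb A_s\,e^{X_s^2}\big),$$
$$\mathcal T=\int_0^\infty\alpha(s)\frac{ds}s,\qquad \eta=\int_0^\infty\beta(s)\frac{ds}s.$$
Also put $\kappa(s)=\operatorname{Str}(X_se^{X_s^2})$ and $\sigma(s)=\operatorname{Tr}(Je^{X_s^2})$. Throughout, we suppress the universal nonzero constants by which [AGS] normalizes each homogeneous component.

We use the following known facts. None requires a spectral hypothesis.

- **(F1)** $s\partial_s\kappa^{[>1]}=d\alpha$ and $s\partial_s\sigma=d\beta$.
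- **(F2)** As $s\to0$, locally uniformly on $B$, the forms $\kappa$ and $\sigma$ tend to the fibre integrals in Theorem A, and $\alpha,\beta=O(s)$.
- **(F3)** As $s\to\infty$, $\kappa\to\operatorname{ch}^\circ_\tau(H)$ and $\sigma\to p_\tau(H)$. The second limit is zero for odd $n$.

Facts (F1) and (F2) are the transgression formulas and local index theorems of [BL, BC, Lo], in the form used in [AGS, §§3, 5, 6]. Fact (F3) follows from [AGS, Theorem 4.1 and §5].

## 3. Negligible families

Over a coordinate ball in $B$, trivialize $E$ and identify the flat bundle $\mathcal F$ with a pullback from $Z$. Fix a smaller closed ball $K$.

Then $d$ does not depend on the base point $y$. The scalar products satisfy $\langle\cdot,\cdot\rangle_y=\langle h_y\cdot,\cdot\rangle_0$ with $h$ local, so $d_y^*=h_y^{-1}d_0^*h_y$. For a coordinate derivative $\partial$ this gives
$$\partial d=0,\qquad \partial d^*=d^*w-wd^*,\qquad w=h^{-1}\partial h.\tag{1}$$

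Put $q=n+1$ and $v(y)=\operatorname{Tr}(1+\Delta_y)^{-q/2}$. By ellipticity, $v$ is bounded on $K$ (see [BFKM] for elliptic theory over $\mathcal A$). Let $\nu_y$ be the spectral measure of $\sqrt{\Delta_y}$ with respect to $\operatorname{Tr}$. Our error term is
$$e_y(s)=\int_{(0,1]}\frac{s\lambda}{(1+s\lambda)^2}\,d\nu_y(\lambda)+\frac{v(y)}s.$$
It is integrable for $ds/s$ whatever the spectrum is. Indeed, for $s_0\ge1$,
$$\Theta_y(s_0):=\int_{s_0}^\infty e_y(s)\frac{ds}s=\int_{(0,1]}\frac{d\nu_y(\lambda)}{1+s_0\lambda}+\frac{v(y)}{s_0}\le(2^{q/2}+1)\,v(y).\tag{2}$$
Both $e_y$ and $\Theta_y$ tend to zero at infinity, by dominated convergence.

### 3.1 Letters and words

For $|\operatorname{Re}z|\ge1$ put $G_z=(z^2+s^2\Delta)^{-1}$ and
$$V_z=sdG_z,\qquad V'_z=sd^*G_z,\qquad W_z=s^2dd^*G_z,\qquad W'_z=s^2d^*dG_z.$$
The operator $G_z$ commutes with $d$ and $d^*$, and $z^2G_z+W_z+W'_z=1$.

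From now on $z$ ranges over the positively oriented boundary $\mathcal C$ of the strip $|\operatorname{Re}z|\le1$. A *letter* is one of the following:

- one of the five operators above, with index $1$, $2$ or $z$;
- a local operator, or a coordinate one-form $dy^j$;
- the scalar $s^{-1}$.

We call $G,V,V'$ *smoothing* letters and $V,V',s^{-1}$ *small* letters. Thus $V$ and $V'$ count as both.

Let $\mathcal P$ be the algebra of operator-valued functions of $(y,s,z)$ spanned over $\mathbb C[z,z^{-1}]$ by products of letters, called words. It contains three ideals:

- $\mathcal I$, spanned by the words with at least one small letter;
- $\mathcal S$, spanned by the words with at least $q$ smoothing letters;
- $\mathcal N$, spanned by the words with both properties.

In particular $\mathcal S\mathcal I+\mathcal I\mathcal S\subset\mathcal N$.

Every letter is smooth in $y$ as an operator on each Sobolev space, and a smoothing letter gains at least one derivative. So elements of $\mathcal S$ are smooth in $y$ in trace norm.

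**Lemma 1.** The spaces $\mathcal P,\mathcal I,\mathcal S,\mathcal N$ are stable under $\partial$. Differentiation does not increase the number of letters $s^{-1}$ in a word.

*Proof.* By (1), $\partial\Delta=dd^*w-dwd^*+d^*wd-wd^*d$. Omitting the index $z$, we obtain
$$\begin{aligned}
\partial G&=-WwG+VwV'-V'wV+GwW',\\
\partial V&=VwW'-WwV,\\
\partial V'&=V'w(1-W)-(1-W')wV',\\
\partial W&=Ww(1-W)-z^2VwV'.
\end{aligned}$$
The first line is $\partial G=-s^2G(\partial\Delta)G$. The others follow from it and (1), using $d^2=(d^*)^2=0$ and
$$sd^*(1-W)=z^2V',\qquad sd(1-W')=z^2V.$$
Finally, $\partial W'=-\partial W-z^2\partial G$.

Every term in the derivative of a smoothing letter contains a smoothing letter. Every term in the derivative of a small letter contains a small letter. The Leibniz rule completes the proof. ∎

**Lemma 2.** For $A\in\mathcal P$ there are $C$ and $k$ such that, for $y\in K$, $s\ge1$ and $z\in\mathcal C$:

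1. $\|A\|\le C|z|^k$;
2. $\|A\|_1\le C|z|^kv(y)$ if $A\in\mathcal S$;
3. $\|A\|_1\le C|z|^ke_y(s)$ if $A\in\mathcal N$.

For $s\le1$, the first two bounds hold with an extra factor $s^{-q-j}$, where $j$ bounds the number of letters $s^{-1}$ in each word. The constants depend only on the expression of $A$ in words and on the norms of the local operators in it.

*Proof.* For $x\ge0$ and $|\operatorname{Re}z|\ge1$ we have $|z\pm ix|\ge1$. Hence $1+x\le3|z|\,|z\pm ix|$, and
$$|z^2+x^2|^{-1}\le9|z|^2(1+x)^{-2}.$$
Each of $d,d^*$ is a contraction times $\sqrt\Delta$. The spectral theorem therefore gives the first bound.

It also shows that a smoothing letter has $L^q$-norm at most $C|z|^2v(y)^{1/q}$ for $s\ge1$, and at most $s^{-1}$ times this for $s\le1$. Hölder's inequality gives the second bound and the assertion for $s\le1$.

For the third bound, a word containing $s^{-1}$ is covered by the second. Any other word in $\mathcal N$ has the form $A_1VA_2$ or $A_1V'A_2$, where $A_1$ and $A_2$ together contain at least $q-1$ smoothing letters. With $\Pi=1_{[0,1]}(\Delta)$,
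$$\|V\Pi\|_1\le C|z|^2\int_{(0,1]}\frac{s\lambda\,d\nu_y(\lambda)}{(1+s\lambda)^2},\qquad \|V(1-\Pi)\|_q\le C|z|^2s^{-1}v(y)^{1/q}.$$
The same estimates hold for $V'$. Estimate $A_1V\Pi A_2$ using the operator norms of $A_1$ and $A_2$. Estimate $A_1V(1-\Pi)A_2$ by Hölder's inequality, using $q-1$ further smoothing letters. ∎

### 3.2 Functions of $X_s$

Write $X=X_s$, and put $r_z=(z-sD)^{-1}=zG_z+V'_z-V_z$. Then
$$(z-X)^{-1}=\sum_{j=0}^{\dim B}r_z\big((R+s^{-1}R')r_z\big)^j\in\mathcal P.\tag{3}$$
Every word in this sum contains a smoothing letter. Since $sD_+r_z=z(V_z+V_z')+W_z-W_z'$, we also have
$$sD_+(2-X)^{-1}\in\mathcal P.\tag{4}$$

Let $\mathcal H$ be the space of entire functions that decrease rapidly on every vertical strip. For $f\in\mathcal H$,
$$f(X)=\frac1{2\pi i}\int_{\mathcal C}f(z)(z-X)^{-1}dz=\frac1{2\pi i}\int_{\mathcal C}(2-z)^qf(z)\,(2-X)^{-q}(z-X)^{-1}dz.\tag{5}$$
The second equality follows from the resolvent identity and Cauchy's theorem. The operator in the last integral lies in $\mathcal S$. For $f(z)=z^ke^{z^2}$, formula (5) gives the usual operator $X^ke^{X^2}$.

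Let $O$ be a local operator or $Js\partial_s\mathbb A_s$. Lemmas 1 and 2, with (4) and (5), give for every multi-index $I$ and all $s>0$
$$\|\partial^I(Of(X))\|_1\le C_I\,v(y)\,(1+s^{-1})^{a}\sup_{z\in\mathcal C}|z|^{k_I}|f(z)|.\tag{6}$$
The exponent $a$ is independent of $I$, by the last sentence of Lemma 1.

Call a family *negligible* if it is a finite sum of integrals $\int_{\mathcal C}f(z)A(z)\,dz$ with $f\in\mathcal H$ and $A\in\mathcal N$. We write $\sim$ for equality modulo negligible families.

An element $A\in\mathcal N$ independent of $z$ is negligible, as one sees by integrating $e^{z^2}z^{-1}A$. Negligible families are stable under $\partial$, and under multiplication by elements of $\mathcal P$ independent of $z$. By Lemmas 1 and 2,
$$A\sim0\quad\Longrightarrow\quad\|\partial^IA\|_1\le C_I\,e_y(s)\quad\text{for all }I\text{ and }s\ge1.\tag{7}$$

Put
$$Q=G_1=(1+s^2\Delta)^{-1},\qquad \Omega=Q^qRQ^q.$$
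The one-form $\Omega$ is nilpotent, so $f(\Omega)$ is a finite Taylor sum.

**Proposition 3.** For $f\in\mathcal H$,
$$f(X)\sim f(\Omega)\,Q^{q+1}\qquad\text{and}\qquad f(X)(1-Q)\sim0.$$

*Proof.* Write $\equiv$ for congruence modulo $\mathcal I$. We have
$$Q-Q^2=V_1V_1'+V_1'V_1,\qquad z^2G_z-Q=(z^2-1)(V_zV_1'+V_z'V_1).$$
Thus $Q^2\equiv Q$ and $r_z\equiv z^{-1}Q$. By (3),
$$(z-X)^{-1}\equiv\sum_jz^{-j-1}Q(RQ)^j\equiv(z-\Omega)^{-1}Q.$$
The same holds with $2$ in place of $z$.

Let $A=(2-X)^{-q}(z-X)^{-1}$. Since $(2-X)^{-q}\in\mathcal S$ and $(z-X)^{-1}(1-Q^q)\in\mathcal I$, we have $A-AQ^q\in\mathcal N$. Moreover $A\equiv(2-\Omega)^{-q}(z-\Omega)^{-1}Q$, and $Q^q\in\mathcal S$. Together these give
$$A-(2-\Omega)^{-q}(z-\Omega)^{-1}Q^{q+1}\in\mathcal N.$$
Insert this in (5) and take the residue at $z=0$. This proves the first assertion. The second follows because $Q^{q+1}(1-Q)\in\mathcal N$. ∎

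Let $P$ be the harmonic projection. As $s\to\infty$, $Q\to P$ in $L^q$. So Proposition 3 recovers the large time limit of [AGS]:
$$f(X_s)\longrightarrow f(PRP)\,P\quad\text{in trace norm}.\tag{8}$$

## 4. Proof of Theorem A

**The torsion integrand.** The function $f(z)=(1+2z^2)e^{z^2}$ is even. By Proposition 3, the positive-degree part of $f(X)$ is equivalent to a linear combination of the operators $\Omega^{2k}Q^{q+1}$ with $k\ge1$.

Since $\Omega$ ends in $Q^q$ and $Q^q(1-Q^{q+1})\in\mathcal I$, we have $\Omega^{2k}Q^{q+1}\sim\Omega^{2k}$. The operator $\Omega$ is odd, is of trace class, and commutes with $N$. Hence
$$\operatorname{Str}(N\Omega^{2k})=\tfrac12\operatorname{Str}[N\Omega,\Omega^{2k-1}]=0.$$
So $\alpha$ is the supertrace of a negligible family.

**The eta integrand.** We have $s\partial_s\mathbb A_s=sD_+-s^{-1}R''$ and $QsD_+=V_1+V_1'$. Since $Q$ commutes with $J$, cyclicity of the trace gives $\beta=\operatorname{Tr}(JY)$, where
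$$Y=sD_+e^{X^2}(1-Q)+(V_1+V_1'-s^{-1}R'')\,e^{X^2}.\tag{9}$$
The second summand is negligible by (5). The first equals
$$sD_+(2-X)^{-1}\cdot f(X)(1-Q),\qquad f(z)=(2-z)e^{z^2},$$
and is negligible by (4) and Proposition 3.

**Large time.** Let $\gamma$ be $\alpha$ or $\beta$. By (7), $|\partial^I\gamma(s)(y)|\le C_Ie_y(s)$ for $s\ge1$. The Sobolev embedding $W^{m+\dim B,1}(K)\subset C^m(K)$ and Fubini's theorem give
$$\int_{s_0}^\infty\|\gamma(s)\|_{C^m(K)}\frac{ds}s\le C_m\int_K\Theta_y(s_0)\,dy.\tag{10}$$
The right side is finite by (2).

**Small time.** For $s\le1$, (F2) gives $\|\gamma(s)\|_{C^0(K)}\le Cs$. By (6), $\|\gamma(s)\|_{C^j(K)}\le C_js^{-a}$ with $a$ independent of $j$. Apply the interpolation inequality
$$\|u\|_{C^m}\le C\|u\|_{C^0}^{1-m/j}\|u\|_{C^j}^{m/j}$$
with $j$ large. This gives
$$\|\gamma(s)\|_{C^m(K)}\le C_ms^{1/2}\qquad(s\le1).\tag{11}$$

Estimates (10) and (11) prove convergence. Integrating (F1), and using (F2) and (F3), gives the formulas for $d\mathcal T$ and $d\eta$. ∎

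## 5. Proof of Theorem B

We work over a ball $K$ as in §3. Every local operator that occurs is now a fixed endomorphism of $\Lambda T^*Z\otimes F$ tensored with the identity. Hence the constants in (6) and (10) are independent of $\xi$. Write $\chi=\tau\circ\xi$.

**Step 1: finite propagation.** Suppose $f(z)=\int\hat f(u)e^{uz}\,du$, with $\hat f$ smooth and supported in $[-\ell,\ell]$. Then $f\in\mathcal H$ and $f(X_s)=\int\hat f(u)e^{uX_s}du$.

The operator $X_s$ differs from $sD$ by an operator of order zero. So the smooth kernel of $f(X_s)$ on the universal cover of $Z$ is supported within distance $s\ell$ of the diagonal. Summing over deck transformations gives, for $O$ as in (6),
$$\operatorname{Tr}\big(Of(X_s)\big)=\sum_{g\in\pi_1Z}\chi(g)\,c_g(y,s).\tag{12}$$
The sum is finite, and the coefficients $c_g$ do not depend on $\xi$.

Fix $\varepsilon\in(0,1)$ smaller than the injectivity radii of the fibres over $K$. If $s\ell\le\varepsilon$, only $g=1$ contributes, so (12) is independent of $\xi$. All of this also holds with $sD$ in place of $X_s$.

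**Step 2: a uniform bound on $v$.** Choose an even Schwartz function $\phi\ge0$ with $\phi\ge1$ on $[-1,1]$ and with Fourier transform supported in $[-\varepsilon,\varepsilon]$. For $\Lambda\ge1$,
$$\nu_y([0,\Lambda])\le\operatorname{Tr}\phi(\sqrt{\Delta_y}/\Lambda).$$
The right side is independent of $\xi$ by Step 1. It is $O(\Lambda^n)$ by Weyl's law for the trivial representation. Thus $v$, and hence $\Theta$, is bounded uniformly in $y\in K$ and $\xi$.

**Step 3: bounded times.** Let $f$ be a polynomial times $e^{z^2}$. Then $\hat f$ is a polynomial times $e^{-u^2/4}$. For $\ell\ge1$, cutting off $\hat f$ gives a decomposition $f=f_\ell+f^\ell$ with
$$\operatorname{supp}\hat f_\ell\subset[-\ell,\ell],\qquad \sup_{z\in\mathcal C}|z|^k|f^\ell(z)|\le C_ke^{-\ell}\quad\text{for all }k.$$

For $s\le\varepsilon$ take $\ell=\varepsilon/s$. By Step 1 and (6), $\gamma_\xi(s)$ differs from the integrand for the trivial representation by $O(s^{-a}e^{-\varepsilon/s})$. Hence $\gamma_\xi(s)=O(s)$ uniformly in $\xi$, and so (11) holds uniformly in $\xi$. Together with (10) and Step 2, this proves part (1).

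Now suppose $\chi_i\to\chi$ pointwise, and fix $s$. Apply (12) to $f_\ell$ and (6) to $f^\ell$. Letting first $i\to\infty$ and then $\ell\to\infty$ shows that $\gamma_{\xi_i}(s)\to\gamma_\xi(s)$ pointwise on $K$. All derivatives are uniformly bounded by (6), so the convergence holds in $C^m(K)$. Dominated convergence then gives, for each $s_0$,
$$\int_0^{s_0}\|\gamma_{\xi_i}(s)-\gamma_\xi(s)\|_{C^m(K)}\frac{ds}s\longrightarrow0.\tag{13}$$

**Step 4: the tails.** The same argument shows that $\operatorname{Tr}e^{-s^2\Delta}$ converges for every $s$. Therefore the spectral measures $\nu_y^i$ converge vaguely to $\nu_y$ on $[0,\infty)$.

The function $1_{[0,1]}(\lambda)/(1+s_0\lambda)$ is upper semicontinuous and has compact support. Hence
$$\limsup_i\int_{[0,1]}\frac{d\nu_y^i}{1+s_0\lambda}\le\int_{[0,1]}\frac{d\nu_y}{1+s_0\lambda}.$$
The atoms at zero are $b_{\xi_i}$ and $b_\xi$. Subtracting them gives
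$$\limsup_i\Theta_y^i(s_0)\le\Theta_y(s_0)+C/s_0+\limsup_i|b_{\xi_i}-b_\xi|.\tag{14}$$
Insert (14) in (10), using the reverse Fatou lemma and the uniform bound of Step 2. Combine the result with (13) and let $s_0\to\infty$. This proves part (2).

**Step 5: towers.** Let $\xi_i$ and $\xi$ be the regular representations of $\Gamma/\Gamma_i$ and $\Gamma$, with their canonical traces. Then $\mathcal T_{\xi_i}$ and $\eta_{\xi_i}$ are the classical forms of $E_i$ divided by $[\Gamma:\Gamma_i]$, and $\chi_i\to\chi$.

By the L²-de Rham theorem, $b_\xi$ is computed from the twisted cellular cochain complex, a finite complex of finitely generated free $\mathbb C\Gamma$-modules. The number $b_{\xi_i}$ is computed from its reduction modulo $\Gamma_i$.

Jaikin-Zapirain [JZ], extending Lück's theorem for rational matrices [Lü], proved the following. For every matrix over $\mathbb C\Gamma$, the normalized ranks of its reductions converge to its von Neumann rank. Hence $b_{\xi_i}\to b_\xi$, and part (3) follows from part (2). ∎

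## 6. Proof of Theorem C

Choose a bundle-like metric and a finite good cover by foliation charts. Let $T$ be the disjoint union of their transversals. Let $E$ be the space of leafwise homotopy classes of leafwise paths starting in $T$.

Then $E\to T$ is a fibre bundle whose fibres are the universal covers of the leaves. The endpoint map $E\to M$ is a local diffeomorphism, and we pull back the metric along it.

Holonomy acts by isometries. So, over compact subsets of $T$, the horizontal lifts of coordinate fields have bounded covariant derivatives of all orders. The operators of §3 are therefore defined and smooth in $y$ on the Sobolev spaces of the fibres, which have bounded geometry.

A partition of unity on $M$ lifts to a function $\varphi\in C_c^\infty(E)$. The Haefliger trace of an invariant smoothing family $A$ is represented by the form $\operatorname{tr}(\varphi A_y)$ on $T$, where $\operatorname{tr}$ is the ordinary operator trace. We use two known facts.

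- **(H1)** On transversely smooth families, the Haefliger trace is a graded trace compatible with the transverse differential. The form $\sigma(s)=\operatorname{tr}(\varphi Je^{X_s^2})$ represents $\int_{\mathcal V}L(T\mathcal V)$, and satisfies (F1) as a Haefliger form [He, BH1, BH2].
- **(H2)** The projection $P$ is transversely smooth, and $\operatorname{sign}(\mathcal V)$ is represented by the graded Chern–Weil form of an invariant connection on $\operatorname{im}P$ that preserves $J$ [BH2, §§4, 5, 10].

**Lemma 4.** There is a function $\hat e(s)\to0$ with $\int_1^\infty\hat e(s)\,ds/s<\infty$ such that, for $Y$ as in (9), every $m$ and $s\ge1$,
$$\|\operatorname{tr}(\varphi JY)\|_{C^m(T)}\le C_m\,\hat e(s).$$
Moreover, $\sigma(s)\to\operatorname{tr}(\varphi Je^{(PRP)^2}P)$ in $C^\infty(T)$.

*Proof.* Replace $\partial_j$ by the derivation $\delta_j=[\nabla_{\partial_j},\,\cdot\,]$. Since $[\nabla,d]=[\nabla^*,d^*]=0$, equation (1) holds with $w=2R(\partial_j)$. Hence Lemma 1 holds. Derivatives of $\operatorname{tr}(\varphi A)$ are sums of terms $\operatorname{tr}(\psi\,\delta_{j_1}\cdots\delta_{j_k}A)$ with $\psi\in C_c^\infty(E)$.

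The local operators that occur are the coordinate components of $J,R,R',R''$ and their $\delta$-derivatives. Given an orthonormal frame $u$ of $T_yT$, express them through the $u$-components of the iterated covariant derivatives of these four tensors, using the Levi-Civita connection of $T$. The coefficients in these expressions are scalars, bounded over compact subsets of $T$.

The $u$-components are bounded invariant families for the lift of $\mathcal V$ to the compact bundle of transverse orthonormal frames. This lifted foliation has the same universal covers of leaves. It has a transversal $\hat T$, the frame bundle of $T$, with an invariant measure $du$ given by Riemannian volume and Haar measure.

Let $\mathcal M$ be its von Neumann algebra of invariant families. It carries the semifinite trace [Co]
$$A\longmapsto\int_{\hat T}\operatorname{tr}(\varphi^{1/2}A_u\varphi^{1/2})\,du.$$
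The operator $(1+\Delta)^{-q/2}$ has finite trace, by bounded geometry. The proof of Lemma 2 used only this fact, the spectral theorem and Hölder's inequality. So Lemma 2 holds in $\mathcal M$, with a single function $\hat e(s)$ in place of $e_y(s)$. This function satisfies (2).

For $\psi\in C_c^\infty(E)$, the sums of $|\psi|$ over the fibres of $E\to M$ are bounded. Polar decomposition and the Cauchy–Schwarz inequality therefore give
$$\int_{\hat T}|\operatorname{tr}(\psi A_u)|\,du\le C_\psi\|A\|_{L^1(\mathcal M)}$$
for the words $A\in\mathcal S$ in question.

Since $Y$ is negligible, every derivative of $\operatorname{tr}(\varphi JY)$ has $L^1(T)$-norm $O(\hat e(s))$. Sobolev embedding gives the first assertion.

In the same way, all derivatives of $\sigma(s)$ are bounded for $s\ge1$. The limit (8) holds in $L^1(\mathcal M)$, so $\sigma(s)$ converges to the stated limit in $L^1(T)$. It therefore converges in $C^\infty(T)$. ∎

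By the trace property in (H1), the form $\operatorname{tr}(\varphi JY)$ represents the Haefliger form $\beta(s)$. To move $Q$ around the trace, one factors $e^{X^2}$ as the square of the smoothing family $e^{X^2/2}$.

Integrate (F1) from $1$ to $s_0$ and let $s_0\to\infty$. The Haefliger relations of [BH2] are closed under $C^1$ limits. So Lemma 4 gives the identity of Haefliger forms
$$\operatorname{tr}(\varphi Je^{(PRP)^2}P)-\sigma(1)=d\int_1^\infty\operatorname{tr}(\varphi JY)\frac{ds}s,$$
with a smooth, compactly supported primitive.

The Gauss–Manin connection $P\nabla P$ and its adjoint are flat. Their mean $P\nabla^uP$ therefore has curvature $-(PRP)^2$, and it preserves $J$. By (H2), the first term on the left represents $\operatorname{sign}(\mathcal V)$. By (H1), $\sigma(1)$ represents $\int_{\mathcal V}L(T\mathcal V)$. ∎

## 7. Topological consequences

In this section $F$ is the trivial line bundle.

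### 7.1 Igusa–Klein torsion

Suppose $B$ is closed and simply connected. Extend the L²-metric on $H$ at a point $0\in B$ to a parallel metric $g_0$. Write the L²-metric as $g_0(S\cdot,\cdot)$, and put $S_u=1-u+uS$.

Let $\mathrm{cs}$ be the transgression of $\operatorname{ch}_\tau^\circ$ from $g_0$ to the L²-metric. Its component of degree $4k$ is a universal constant times
$$\int_0^1\operatorname{Str}\big(S_u^{-1}\partial_uS_u\,(S_u^{-1}dS_u)^{4k}\big)\,du.\tag{15}$$
By Theorem A, $\mathcal T+\mathrm{cs}$ is closed in positive degrees.

**Corollary D.** Suppose also that $Z$ is oriented and odd-dimensional. For every tower as in Theorem B(3) and every $k\ge1$, the Igusa–Klein torsions satisfy
$$\lim_{i\to\infty}\frac{\tau^{IK}_{2k}(E_i/B)}{[\Gamma:\Gamma_i]}=c_k\big[\mathcal T^{(2)}+\mathrm{cs}^{(2)}\big]^{[4k]}\in H^{4k}(B;\mathbb R),$$
with a universal constant $c_k\ne0$. In particular, the limit exists and depends only on $\tilde E$.

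*Proof.* Puchol–Zhang–Zhu [PZZ, Theorem 0.1′] prove that Igusa–Klein torsion is a universal multiple of the Bismut–Lott torsion class, for bundles with closed oriented odd-dimensional fibre and unipotent fibrewise cohomology. For $E_i\to B$ that class is $[\mathcal T+\mathrm{cs}]$. By Theorem B, it suffices to show that (15), with normalized traces, converges boundedly and pointwise.

Use the trivialization of §3 over a ball containing $0$ and $y$, and identify $H$ with $\operatorname{im}P_0$. The harmonic representative at $y$ of a closed form $x$ is $P_yx$. Its derivative in $y$ lies in $\overline{\operatorname{im}d}$. Hence
$$S=P_0h_yP_yP_0,\qquad \partial S=P_0h_yP_ywP_yP_0.$$

The norms on cohomology are quotient norms. So $c^{-1}\le S\le c$ with $c$ independent of $i$. This gives boundedness. It also lets us approximate $S_u^{-1}$ uniformly by polynomials in $S$. It remains to prove convergence of the traces of words in $P_0$, $P_y$ and local operators that contain at least one projection.

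Choose an even Schwartz function $\phi$ with $\phi(0)=1$ and compactly supported Fourier transform. Replace each projection by the corresponding operator $\phi(s\sqrt\Delta)$. This changes the trace by at most $C(\Theta_0^i(s)+\Theta_y^i(s))$.

By (14) and Step 5, the upper limit in $i$ of this error tends to zero as $s\to\infty$. The error for $\tilde E$ tends to zero as well. The new words have finite propagation, so their traces converge as in (12). ∎

### 7.2 Higher rho classes

A bundle $E\to B$ need not have a global fibrewise universal covering, but it has one over each ball in $B$. The forms given by Theorem A agree on overlaps. So they define global forms $\mathcal T^{(2)}$ and $\eta^{(2)}$. Theorem A shows that:

- $\mathcal T^{(2)}$ is closed if $Z$ is L²-acyclic;
- $\eta^{(2)}-\eta(E/B)$ is closed if the fibres are oriented and odd-dimensional.

Applying this to $E\times\mathbb R\to B\times\mathbb R$ shows that their cohomology classes are independent of the metric and the horizontal distribution. They are therefore characteristic classes of smooth $Z$-bundles. Denote the second by $\rho^{(2)}(E/B)\in H^{\mathrm{even}}(B;\mathbb R)$. Its degree-zero part is the Cheeger–Gromov invariant $\rho^{(2)}(Z)$.

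The next result confirms the conjecture in [AGS, Remark 7.4] for product fibre homotopy types over spheres, in a stable range and for residually finite groups.

**Corollary E.** Let $Z$ be closed, connected and oriented, of odd dimension $n$. Suppose $\pi=\pi_1Z$ is residually finite and not torsion-free. Let $k\ge2$ satisfy $n+k\equiv3\pmod 4$ and $n\ge3k+10$. Then there are infinitely many fibre homotopy trivial smooth $Z$-bundles over $S^k$ whose classes $\rho^{(2)}$ are pairwise distinct in $H^k(S^k;\mathbb R)$.

*Proof.* We first show that, for a fibre homotopy trivial bundle $E\to S^k$,
$$\rho^{(2)}(E)=c\int_{S^k}\rho^{(2)}(E/S^k),\tag{16}$$
where $c$ depends only on the dimensions.

Dai's theorem [Dai] expresses the adiabatic limit of the signature eta invariant of $E$ as a sum of three terms.

1. The first is $c\int_BL(TB)\,\eta(E/B)$. On the round sphere, only the degree-zero part of $L(TB)$ is nonzero.
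2. The second is the eta invariant of the signature operator of $B$ with coefficients in $H^*(Z)$. This operator exchanges the coefficients $H^{<n/2}$ and $H^{>n/2}$. Its spectrum is therefore symmetric, and the term vanishes.
3. The third vanishes when the Leray spectral sequence degenerates at $E_2$, as it does here.

We have $\pi_1E=\pi$, and the same reasoning applies to the members $E_i$ of a residual tower. The difference $\eta(E_i)/[\pi:\Gamma_i]-\eta(E)$ is independent of the metric. Hence
$$\frac{\eta(E_i)}{[\pi:\Gamma_i]}-\eta(E)=c\int_{S^k}\Big(\frac{\eta(E_i/S^k)}{[\pi:\Gamma_i]}-\eta(E/S^k)\Big).$$
Theorem B, applied to $E\to S^k$ and to $E\to\mathrm{pt}$, now gives (16).

To construct the bundles, let $G(Z)$ be the monoid of self-homotopy equivalences and $\widetilde{\operatorname{Diff}}(Z)$ the group of block diffeomorphisms. Wall realization is a homomorphism
$$L^s_{n+k+1}(\mathbb Z\pi)\longrightarrow\pi_k\big(G(Z)/\widetilde{\operatorname{Diff}}(Z)\big).$$
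It sends $x$ to a block bundle whose total space $E_x$ is normally cobordant to $Z\times S^k$ with surgery obstruction $x$.

Chang and Weinberger [CW] show that, for such a cobordism,
$$\rho^{(2)}(E_x)-\rho^{(2)}(Z\times S^k)=\pm\big(\operatorname{sign}^{(2)}x-\operatorname{sign}x\big).$$
They also show that this homomorphism in $x$ is nonzero when $\pi$ has torsion. Fix $x$ outside its kernel.

The bound on $n$ puts $k+2$ in the concordance stable range [Ig]. In this range the map
$$\pi_k\big(G(Z)/\operatorname{Diff}(Z)\big)\longrightarrow\pi_k\big(G(Z)/\widetilde{\operatorname{Diff}}(Z)\big)$$
is surjective after inverting $2$ [BuL]. So there is an integer $r>0$ such that every $E_{jrx}$, $j\in\mathbb Z$, is the total space of a fibre homotopy trivial smooth bundle. Their Cheeger–Gromov invariants are pairwise distinct. By (16), so are their rho classes in degree $k$. ∎
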